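\documentclass[12pt,a4paper]{article}
\usepackage[textwidth=16cm,top=2.2cm,textheight=24cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\br}{\bar\rho}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\ }

\begin{document}
\title{Large charge fluctuations in the\\ ground state of the electron gas}
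\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The law of Jancovici, Lebowitz and Manificat describes large charge
fluctuations in a classical Coulomb gas. We prove a counterpart for the
ground state of the three-dimensional electron gas. It has sharp constants
and holds at every density and in the thermodynamic limit.

Consider a smooth domain of size $R$ and surface area $A$ in a gas of density
$\br$. An excess or deficit of at least $Q$ particles, where
$R^2\ll Q\ll R^3$, has probability $\exp\big(-(1+o(1))Q^3/(3\br^{3/2}A^2)\big)$.
For balls and $Q$ of order $R^3$ we find an explicit rate, which differs from
the electrostatic rate of a classical plasma at any temperature. The proof uses
no positivity of the wave function. It combines a local energy estimate with
a log-convexity argument along Euler--Poisson flows in imaginary time.
\end{abstract}

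\section{Introduction}
\label{s:Intro}

We consider $N$ electrons on the torus $\T=(\R/L\mathbb Z)^3$, in a uniform
neutralizing background of density $\br=N/L^3$. In suitable units the
Hamiltonian is
\begin{equation}\label{eq:H}
H=-\frac12\sum_{i=1}^N\Delta_i+\sum_{i<j}g(x_i-x_j),\qquad
-\Delta g=\delta_0-L^{-3},\quad \int_\T g=0 .
\end{equation}
It acts on the antisymmetric part of $L^2(\T;\mathbb C^q)^{\otimes N}$, where
$q\ge1$ is the number of spin states. Everything below also holds for bosons.
The density $\br>0$ is arbitrary but fixed, and $\omega=\sqrt{\br}$ is the
plasma frequency. Let $\Psi$ be any normalized ground state, and let $\PP$ be
the law of the positions under $|\Psi|^2$. We write
\[
\mu=\sum_{i=1}^N\delta_{x_i}\qquad\text{and}\qquad \cQ(D)=\mu(D)-\br\,|D| .
\]
The problem is to find the probability of a large charge $\cQ(D)$ in a domain
$D$ of size $R$, where $L\to\infty$ first and then $R\to\infty$.

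For the classical gas the answer was predicted by Jancovici, Lebowitz and
Manificat \cite{JLM93}. In three dimensions the logarithmic cost of a charge
$Q$ should be of order $Q^2/R^2$ for $R\ll Q\ll R^2$, of order $Q^3/R^4$ for
$R^2\ll Q\lesssim R^3$, and of order $Q^2/R$ beyond. The planar version is
proved for the Ginibre ensemble \cite{Shi06,FL22}, and for the related zeros of
the Gaussian entire function \cite{NSV08}. For general classical Coulomb gases
we refer to the local laws in \cite{AS21} and the overcrowding bounds in
\cite{Tho24}.

For the quantum gas, rigorous work has mainly concerned the energy, see
\cite{LN75,GS94,GMB26}. Plasmons were studied within an effective high-density
theory in \cite{CHN22}. A large-deviation principle was proved in
\cite{HJJ20} for a quasi-one-dimensional jellium with Boltzmann statistics. In
physics there are two predictions for ground-state fluctuations. The theory of
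Bohm and Pines \cite{BP53,PN66} says that, on large scales, $|\Psi|^2$ looks
like a classical plasma at temperature $\omega/2$. The instanton method of
Abanov \cite{Aba06,AG24} computes rare events from fluid equations in imaginary
time. To our knowledge, no large-deviation asymptotics of either kind have been
proved for the ground state of \eqref{eq:H}.

There are two obstacles. First, the ground state changes sign. Path integrals
therefore give no lower bounds, and cancellations could make a rare event much
rarer than predicted. Second, the usual energy estimates have errors of order
$N$, whereas the effect we look for stays bounded as $N\to\infty$.

Our main result is Theorem \ref{th:main}. For a smooth bounded open set
$\Omega$ and $R^2\ll Q\ll R^3$ it gives
\begin{equation}\label{eq:I.thin}
\log\PP\big(\pm\cQ(R\Omega)\ge Q\big)
=-(1+o(1))\,\frac{Q^3}{3\br^{3/2}\,|\partial\Omega|^2R^4}.
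\end{equation}
It also shows that the logarithmic cost of finding $y^3$ times the normal number
of particles in the ball $B_R$, for any $y>0$, is $(I(y)+o(1))\br^{3/2}R^5$, where
\begin{equation}\label{eq:I.rate}
I(y)=8\pi\,\bigg|\int_1^y a^2\int_1^a(a-r)\sqrt{\frac{r+2a}{3r}}\dd r\dd a\,\bigg| .
\end{equation}
Both statements are uniform in $L\ge R^2$. Formula \eqref{eq:I.thin} is the
classical law at the Bohm--Pines temperature. Formula \eqref{eq:I.rate} is an
instanton action and is not electrostatic. For instance, it grows like $y^5$,
while the classical cost grows like $y^6$.

In Section \ref{s:Setting} we introduce the electron gas with a non-uniform
background. Section \ref{s:Local} removes the second obstacle. We show that, in
every state, the energy in a set $S$ is bounded by a multiple of the total
excitation energy plus $|S|$. This is a quantum relative of the local laws of
\cite{AS21}. Like them it rests on screening, an idea developed in \cite{SS12}.
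Here the screening has to be carried out by operations on quantum states.

Section \ref{s:Tilt} removes the first obstacle. We multiply $\Psi$ by
$\exp\sum_i\phi_t(x_i)$ and view the result as the solution of a parabolic
equation. The Rayleigh quotient of such a solution can grow only through the
time dependence of the operator. This is the log-convexity principle of Agmon
and Nirenberg \cite{AN67}; see \cite{FH82} for related arguments on $N$-body
eigenfunctions. We control the time dependence by a commutator estimate of the
type introduced by Lebl\'e and Serfaty \cite{LS18,Ser20}, which was applied to
real-time quantum dynamics in \cite{GP22}. The estimate closes if $\phi_t$
approximately solves the attractive Euler--Poisson system, whose variational
theory is due to Loeper \cite{Loe06}. In Section \ref{s:Layer} we insert flows
supported in a layer around the boundary of the domain. Their action is
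computed in Appendix \ref{s:App}.

We finally state what is not proved. We do not treat charges $Q=O(R^2)$, and we
give no asymptotics for $Q\gg R^3$. For a completely empty ball we obtain only
the upper bound, since our lower bound needs $y>0$.

\section{The electron gas with a general background}
\label{s:Setting}

The tilted states of Section \ref{s:Tilt} will have low energy with respect to
a modified background. We therefore need estimates that are uniform over a class
of backgrounds.

\subsection{Energy and electric field}
\label{ss:Field}

We write $|x|$ for the distance to the origin in $\T$ and
$\langle x\rangle=1+|x|$. By scaling, $|g(x)|\le C|x|^{-1}$ and
$|D^2g(x)|\le C|x|^{-3}$ for $x\neq0$. We set
\[
\|f\|_{-1}^2=\iint g(x-y)f(x)f(y)\dd x\dd y=\|\nabla g*f\|_2^2,
\]
so that $\|\Div Y\|_{-1}\le\|Y\|_2$.

\begin{definition}\label{def:adm}
A background $\rho:\T\to\R$ is called $M$-admissible if
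$M^{-1}\le\rho\le M$, $\int\rho=N$, and $\|\rho\|_{-1}^2\le MN$.
\end{definition}

Unless stated otherwise, constants $C$ and the constants in $\lesssim$ depend only
on $\br$ and $M$, and $L$ is larger than such a constant.

Let $\mu$ be the sum of finitely many atoms and a bounded density. We put
\[
\sigma=\mu-\rho,\qquad
V_\rho(\mu)=\frac12\iint_{x\ne y}g(x-y)\dd\sigma(x)\dd\sigma(y).
\]
For any number $n$ of particles we define
$H_\rho=-\frac12\sum_i\Delta_i+V_\rho(\sum_i\delta_{x_i})$. This operator is
self-adjoint on the Sobolev space $H^2$ and has compact resolvent. Its quadratic
form is denoted by $H_\rho[\psi]$ and its lowest eigenvalue by $e_n(\rho)$, and
we set $e(\rho)=e_N(\rho)$. Note that $H_{\br}=H$.

Fix a smooth radial probability density $\chi$ supported in $B_{1/2}$. With
$g_0=1/(4\pi|x|)$ let
\[
k=g_0-\chi*\chi*g_0,\qquad K=-\nabla(g_0-\chi*g_0),\qquad
\bE=-\nabla\chi*g*\sigma .
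\]
By Newton's theorem $k\ge0$, and $k$ and $K$ are integrable and supported in
$B_1$. We have
\begin{equation}\label{eq:div}
\Div K=\delta_0-\chi,\qquad \Div\bE=\chi*\sigma-L^{-3}\sigma(\T),\qquad
-\nabla g*\sigma=\bE+K*\sigma .
\end{equation}
Since $g=\chi*\chi*g+k-L^{-3}\int k$, the energy splits as
\begin{equation}\label{eq:split}
V_\rho(\mu)=\frac12\int|\bE|^2+\frac12\iint_{x\ne y}k(x-y)\dd\sigma\dd\sigma
-c'\sum_x\mu(\{x\})^2-c''\frac{\sigma(\T)^2}{L^3},
\end{equation}
where $0\le c',c''\lesssim1$. If $\mu$ is a configuration of at most $N$
particles, testing $\Div\bE$ with a cut-off function gives
\begin{equation}\label{eq:count}
n_\mu(x):=1+\mu(B_2(x))\lesssim1+\int_{B_4(x)}|\bE| .
\end{equation}
The \emph{local energy} of a normalized $N$-particle state $\psi$ in a set
$S\subset\T$ is
\[
\cL_{\rho,S}[\psi]=\int_{\T^N}\sum_i1_S(x_i)|\nabla_i\psi|^2
+\Big(\sum_{i\ne j}1_S(x_i)k(x_i-x_j)+\int_S(1+|\bE|^2)\Big)|\psi|^2 .
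\]

\subsection{Changing the number of particles}

The construction in Section \ref{s:Local} does not conserve the number of
particles. The next lemma bounds the resulting loss.

\begin{lemma}\label{le:number}
For $M$-admissible $\rho$ and all $n\ge0$ we have
\[
e_n(\rho)\ge e(\rho)-C\big(|n-N|+(n-N)^2/N\big).
\]
\end{lemma}

\begin{proof}
Let $n>N$, and let $\langle\cdot\rangle$ be the expectation in an $n$-particle
ground state. Tracing out one particle and dropping its kinetic energy gives
\[
e_{n-1}(\rho)\le e_n(\rho)-\frac1n\Big\langle 2V_{\rho/2}(\mu)-\frac14\|\rho\|_{-1}^2\Big\rangle .
\]
By \eqref{eq:split}, $V_{\rho/2}(\mu)\ge-Cn^2/N$. Hence
$e_{n-1}(\rho)\le e_n(\rho)+Cn/N$, and summation proves the claim for $n>N$.

For $n<N$ we show $e_{n+1}(\rho)\le e_n(\rho)+C$. A Slater determinant of plane
waves, or the constant function for bosons, gives $e_n(\rho)\lesssim N$. By
\eqref{eq:split}, an $n$-particle ground state $\psi$ therefore satisfies
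$\langle\int|\bE|^2\rangle\lesssim N$.

Choose smooth functions with $\zeta_0^2+\zeta_1^2=1$, $\zeta_0=0$ on $B_{1/2}$,
and $\zeta_1=0$ outside $B_1$. For $y\in\T$ and $A\subset\{1,\dots,n\}$ consider
\[
\psi\prod_{i\in A}\zeta_1(x_i-y)\prod_{i\notin A}\zeta_0(x_i-y).
\]
We trace out the $m=|A|$ variables in $A$ and add $m+1$ particles in a fixed
state supported in $B_{1/2}(y)$. Using Dirichlet eigenfunctions of a cube, we
take this state with density $O(m+1)$ and with kinetic and pair energies
$O((m+1)^2)$. The old and new particles have disjoint supports, so there are no
exchange terms between them. Summing over $A$ yields a mixed state of $n+1$
particles.

By the IMS localization formula, the kinetic energy has increased by at most
$C\langle n_\mu(y)^2\rangle$. The same bound holds for the last three terms of
\eqref{eq:split}. The change of $\mu$ is supported in $B_1(y)$, has total mass
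$1$, and has total variation at most $2m+1$. With $U=\chi*\chi*g*\sigma$, the
term $\frac12\int|\bE|^2$ thus increases by at most
\[
U(y)+Cn_\mu(y)\int_{B_2(y)}|\bE|+Cn_\mu(y)^2 .
\]
We average over $y\in\T$ and use $\int U=0$ and \eqref{eq:count}. The total
increase is at most $C+CL^{-3}\langle\int|\bE|^2\rangle\lesssim1$.
\end{proof}

\section{A local energy estimate}
\label{s:Local}

The following estimate is what makes our results independent of the size of the
system.

\begin{theorem}[Local energy]\label{th:local}
Let $\rho$ be $M$-admissible, and let $S\subset\T$ be a closed set that is a
union of balls of radius $1$. Then every normalized $N$-particle state
$\psi\in H^1$ satisfies
\[
\cL_{\rho,S}[\psi]\lesssim H_\rho[\psi]-e(\rho)+|S| .
\]
\end{theorem}

The proof constructs a state of lower energy. We want to replace $\bE$ by
$(1-\Theta)\bE$ for a cut-off $\Theta$. To do so we remove a fraction $\Theta$ of
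the particles and add new ones with density close to
$\Theta\rho-\nabla\Theta\cdot\bE$. This density must be positive, so $\Theta$ has
to be constant where the field is very large. Both $\Theta$ and the new density
depend on the field. We therefore measure the field first, and we do so coarsely
enough that the cost in kinetic energy is local.

\medskip\noindent\textit{Proof of Theorem \ref{th:local}:}
Let $\delta\in(0,1/10)$ be small and put $\ell=\delta^{-4}\le L$. The parameter
$\delta$ is fixed in Step 6. Until then no implicit constant depends on it.

\step{Step 1. Weights and covering:}
We define
\[
\lambda(x)=\ell+\dist(x,S),\qquad
\theta(x)=\frac{\ell}{10}\int_S(\ell+|x-y|)^{-4}\dd y .
\]
These functions satisfy
\begin{equation}\label{eq:theta}
\theta\le\frac12,\qquad |\nabla\theta|\le\frac{4\theta}\lambda,\qquad
\int\theta\lesssim|S|,\qquad
\frac{\ell}{\lambda^4}\lesssim\theta\lesssim\frac\ell\lambda,\qquad
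\theta*\langle\cdot\rangle^{-6}\lesssim\theta .
\end{equation}
The lower bound on $\theta$ holds because $S$ is a union of unit balls. The last
bound holds for the kernel $(\ell+|x|)^{-4}$ itself, as one sees by splitting the
convolution at distance $(\ell+|x|)/2$.

Choose a maximal family of disjoint balls $B(y_j,\delta\lambda_j/3)$, where
$\lambda_j=\lambda(y_j)$. Since $\lambda$ is $1$-Lipschitz, the balls
$B_j=B(y_j,\delta\lambda_j)$ cover $\T$ and have bounded overlap. We fix a
measurable partition of $\T$ into sets $A_j\subset B_j$. We also fix smooth
probability densities $\varphi_j$, supported in $B_j$, with
$\varphi_j+|\nabla\varphi_j|\lesssim|B_j|^{-1}$.

\step{Step 2. The first measurement and the cut-off:}
Let $\vartheta\in C_c^\infty((-1,1))$ be real and even with $\int\vartheta^2=1$.
Given symmetric Lipschitz functions $F_j$ of the configuration, we put
\begin{equation}\label{eq:meas}
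\psi_z=\psi\prod_j\lambda_j^{-1/4}\,\vartheta\big(\lambda_j^{-1/2}(z_j-F_j)\big).
\end{equation}
Then $|\psi_z|^2$ is a joint probability density for the configuration and the
outcome $z$. Given the configuration, the errors $z_j-F_j$ are independent,
centered, and bounded by $\lambda_j^{1/2}$. Since $\int\vartheta\vartheta'=0$, we
have pointwise
\begin{equation}\label{eq:IMS}
\int|\nabla_i\psi_z|^2\dd z=|\nabla_i\psi|^2
+\|\vartheta'\|_2^2\,|\psi|^2\sum_j\lambda_j^{-1}|\nabla_iF_j|^2 .
\end{equation}

We apply this to $F_j=\big(|B_j|^{-1}\int_{B_j}|\bE|^2\big)^{1/2}$. From
$|\nabla_i\bE(x)|\lesssim\langle x-x_i\rangle^{-3}$ we obtain
\begin{equation}\label{eq:gradF}
|\nabla_iF_j|^2\lesssim|B_j|^{-1}\int_{B_j}\langle x-x_i\rangle^{-6}\dd x .
\end{equation}
Together with \eqref{eq:theta} this gives
\begin{equation}\label{eq:cost}
\sum_{i,j}\lambda_j^{-1}|\nabla_iF_j|^2
\lesssim\delta^{-3}\int\lambda^{-4}*\langle\cdot\rangle^{-6}\dd\mu
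\lesssim\int\theta\dd\mu .
\end{equation}

We call $j$ \emph{bad} if $z_j\ge c_1\lambda_j$, and \emph{good} otherwise. The
constant $c_1=c_1(M)$ is chosen in Step 3, and we assume $\ell^{-1/2}\le c_1/2$.
Almost surely, $F_j\ge c_1\lambda_j/2$ for bad $j$ and $F_j\le2c_1\lambda_j$ for
good $j$. Let $B$ be the union of the closures of the bad balls, and set
\[
\Theta(x)=\sup_{y,\,\Gamma}\ \theta(y)\exp\Big(-4\int_\Gamma\frac{1_{\T\setminus B}}{\lambda}\dd s\Big),
\]
where $\Gamma$ runs over the Lipschitz paths from $y$ to $x$. Then
\begin{equation}\label{eq:Theta}
\theta\le\Theta\le\tfrac12,\qquad|\nabla\Theta|\le4\Theta/\lambda,\qquad
\Theta\text{ is constant on each bad ball}.
\end{equation}
In particular, $\Theta$ is comparable to $\Theta_j:=\Theta(y_j)$ on $B_j$, and it
varies by a bounded factor over bounded distances.

A path that avoids $B$ contributes at most $\theta(x)$ to the supremum. Any other
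path has a last point $y'$ in $B$, say $y'\in\overline{B_j}$ with $j$ bad. The
integral of $1/\lambda$ over the rest of the path is at least
$\log(1+|x-y'|/\lambda(y'))$. Hence
\[
\Theta(x)\lesssim\max\Big\{\theta(x),\ \max_{j\text{ bad}}\Theta_j\big(1+|x-y_j|/\lambda_j\big)^{-4}\Big\}.
\]
We have $\lambda(x)\le\lambda_j+|x-y_j|$, and
$\int_{B_j}\Theta|\bE|^2\gtrsim\delta^3\Theta_j\lambda_j^5$ for bad $j$. Thus,
almost surely,
\begin{equation}\label{eq:vol}
\int(\Theta+\Theta^2\lambda)\lesssim\ell|S|+\sum_{j\text{ bad}}\Theta_j\lambda_j^4
\lesssim\ell|S|+\delta\int\Theta|\bE|^2 .
\end{equation}

\step{Step 3. The second measurement and the new density:}
For fixed $z$ we put
\[
m_j=\int_{A_j}\nabla\Theta\cdot\bE,\qquad a_j=\Theta_j|B_j|/\lambda_j,\qquad F_j'=m_j/a_j .
\]
For bad $j$ we have $m_j=0$. Moreover $|F_j'|\lesssim F_j$, and $F_j'$ satisfies
\eqref{eq:gradF}. We apply \eqref{eq:meas} to $\psi_z$ with the functions $F_j'$,
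$j$ good, and obtain functions $\psi_{z,z'}$. The cost in kinetic energy is again
bounded by \eqref{eq:cost}. For the rest of the proof, $\EE$ denotes the expectation
for the joint density $|\psi_{z,z'}|^2$.

The removal probability and the new density are
\[
p=\chi*\Theta,\qquad \nu=\Theta\,(\chi*\rho)-\sum_{j\text{ good}}a_jz_j'\varphi_j .
\]
They depend only on $(z,z')$. Whenever $\psi_{z,z'}\ne0$, the sum is bounded by
$Cc_1\Theta$, with $C$ independent of $c_1$. We fix $c_1$ such that
$Cc_1\le1/(2M)$. Then $p$ and $\nu$ are comparable to $\Theta$, and
$|\nabla p|+|\nabla\nu|\lesssim\Theta$.

Put $\xi_j=a_jz_j'-m_j$ for good $j$, and $\xi_j=0$ for bad $j$. Then
$|\xi_j|\le\Theta_j|B_j|\lambda_j^{-1/2}$. By \eqref{eq:div},
\begin{equation}\label{eq:mass}
\int p\dd\mu=\int\Theta\,(\chi*\rho)-\int\nabla\Theta\cdot\bE=\int\nu+\sum_j\xi_j,
\qquad\text{so}\qquad\int\Theta\dd\mu\lesssim\int\Theta .
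\end{equation}

\step{Step 4. Exchanging the particles:}
Fix $(z,z')$ with $\psi_{z,z'}\neq0$. Let $\langle\cdot\rangle$, $\gamma$ and $n_1$ be the
expectation, the one-body density matrix and the density of the normalized state
$\psi_{z,z'}$.

Let $u_0$ be smooth, real, even and supported in a small ball, with
$\|u_0\|_2=1$. In the first spin component we define the kernel
\[
\gamma_+(x,y)=\sqrt{\nu(x)}\,(u_0*u_0)(x-y)\sqrt{\nu(y)} .
\]
It has density $\nu$ and kinetic energy $O(\int\Theta)$. Convolution with
$u_0*u_0$ has norm at most $\|u_0\|_1^2$. We may therefore fix $u_0$, depending only on
$M$, such that $0\le p^{-1/2}\gamma_+p^{-1/2}\le1$.

On a second copy of Fock space, take the gauge-invariant quasi-free state with
one-body density matrix $p^{-1/2}\gamma_+p^{-1/2}$. We restrict the product of the
two states to the algebra generated by the annihilation operators
\[
\sqrt{1-p(x)}\;a_{\rm I}(x)+\sqrt{p(x)}\;a_{\rm II}(x),
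\]
where $a_{\rm I}$ and $a_{\rm II}$ belong to the two copies. This defines a new state
$\langle\cdot\rangle'$ on Fock space. We refer to \cite[Sec.\,5.2]{BR97} for
quasi-free states and to \cite{Lew11} for restrictions of this kind.

The new one-body density matrix is $\sqrt{1-p}\,\gamma\sqrt{1-p}+\gamma_+$. For any
function $f$ we have
\[
|\nabla(\sqrt{1-p}\,f)|^2\le(1-p/2)|\nabla f|^2+Cp|f|^2 .
\]
Let $T_p$ denote the quadratic form $\sum_i\int p(x_i)|\nabla_i\cdot|^2$. In view of
\eqref{eq:mass}, the kinetic energy changes by at most
$-\frac14\langle T_p\rangle+C\int\Theta$.

Set $\mu'=(1-p)\mu+\nu$. By Wick's rule, the new pair density is the expectation of the
off-diagonal part of $\mu'\otimes\mu'$, plus an exchange term $X$. For both statistics,
\[
|X(x,y)|\le|\gamma_+(x,y)|^2+2\sqrt{n_1(x)n_1(y)}\,|\gamma_+(x,y)| .
\]
Consequently $\iint(1+|g(x-y)|)|X|\lesssim\int\Theta(1+n_1)\lesssim\int\Theta$. Thus the new
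potential energy is $\langle V_\rho(\mu')\rangle+O(\int\Theta)$. For the particle number
$\mathcal N$, the same formulas and \eqref{eq:mass} give
\[
\langle(\mathcal N-N)^2\rangle'=\Big\langle\Big(\sum_j\xi_j\Big)^2\Big\rangle+O\Big(\int\Theta\Big)
\lesssim\Big(1+\int\Theta\Big)^2 .
\]
Since $\int\Theta\lesssim N$, Lemma \ref{le:number} implies
\begin{equation}\label{eq:lower}
\langle H_\rho\rangle'\ge e(\rho)-C\Big(1+\int\Theta\Big).
\end{equation}
Finally, let $\bE'$ be the field of $\mu'$. We compare the terms of \eqref{eq:split},
using $k\ge0$, $\sigma(\T)=0$ and \eqref{eq:mass}. This yields
\begin{equation}\label{eq:Vnew}
V_\rho(\mu')\le V_\rho(\mu)+\frac12\int\big(|\bE'|^2-|\bE|^2\big)
-\frac12\sum_{i\ne j}p(x_i)k(x_i-x_j)+C\int\Theta .
\end{equation}

\step{Step 5. The new field:}
Let $\nu_0=\Theta\,(\chi*\rho)-\sum_jm_j\varphi_j$, so that
$\nu=\nu_0-\sum_j\xi_j\varphi_j$ and $|\nu_0|\lesssim\Theta$. From \eqref{eq:div} we find
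\begin{align*}
\chi*(\mu'-\rho)={}&\Div\big((1-\Theta)\bE-K*\nu_0\big)
+\sum_j\big(1_{A_j}\nabla\Theta\cdot\bE-m_j\varphi_j\big)\\
&+\sum_i\chi(\cdot-x_i)\big(\Theta-p(x_i)\big)-\sum_j\xi_j\,\chi*\varphi_j .
\end{align*}
Every term of the first two sums has mean zero. By the Poincar\'e inequality, a
mean-zero function $f$ supported in a ball of radius $r$ is the divergence of a field
that is supported in this ball and has $L^2$ norm at most $Cr\|f\|_2$. For the first sum
these fields have norms $O(\delta\Theta_j\|\bE\|_{L^2(B_j)})$. For the second sum
they have norms $O(\Theta(x_i)/\ell)$. Hence
\[
\chi*(\mu'-\rho)=\Div\big((1-\Theta)\bE+Y\big)-\sum_j\xi_j\,\chi*\varphi_j ,
\]
where $Y$ does not depend on $z'$. By \eqref{eq:count},
\[
\int\frac{|Y|^2}\Theta\lesssim\int\Theta+\delta^2\int\Theta|\bE|^2+\ell^{-2}\int\Theta n_\mu^2
\lesssim\int\Theta+\delta^2\int\Theta|\bE|^2 .
\]
Convexity gives $|(1-\Theta)\bE+Y|^2\le(1-\Theta)|\bE|^2+|Y|^2/\Theta$.

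Given $z$ and the configuration, the $\xi_j$ are independent and centered. Moreover
$\|\chi*\varphi_j\|_{-1}^2\lesssim(\delta\lambda_j)^{-1}$, so that
$\sum_j\xi_j^2\|\chi*\varphi_j\|_{-1}^2\lesssim\int\Theta^2\lambda$. Since
$\|\bE'\|_2=\|\chi*(\mu'-\rho)\|_{-1}$, we arrive at
\begin{equation}\label{eq:field}
\EE\int\big(|\bE'|^2-|\bE|^2\big)\le-(1-C\delta^2)\,\EE\int\Theta|\bE|^2+C\,\EE\int(\Theta+\Theta^2\lambda).
\end{equation}

\step{Step 6. Conclusion:}
By \eqref{eq:IMS}, \eqref{eq:cost} and \eqref{eq:mass}, the two measurements raise the
mean energy by at most $C\,\EE\int\Theta$. We average \eqref{eq:lower} over the
outcomes and insert the kinetic bound of Step 4, \eqref{eq:Vnew} and
\eqref{eq:field}. With \eqref{eq:vol} we obtain
\[
\EE\Big[\frac14\langle T_p\rangle+\frac12\sum_{i\ne j}p(x_i)k(x_i-x_j)
+\Big(\frac12-C\delta\Big)\int\Theta|\bE|^2\Big]\le H_\rho[\psi]-e(\rho)+C\ell|S| .
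\]
We now fix $\delta$ with $C\delta\le1/4$. For all outcomes we have
$p,\Theta\gtrsim\ell^{-3}$ on $S$. The measurements do not change the law of the
configuration, and by \eqref{eq:IMS} they do not decrease the kinetic energy in $S$.
The left-hand side therefore controls $\cL_{\rho,S}[\psi]-|S|$. \qed

\section{Tilting the ground state}
\label{s:Tilt}

We now compute exponential moments under $\PP$. In this section $S_0\subset\T$ is a
nonempty closed set, and $S=\{x:\dist(x,S_0)\le10\}$.

\subsection{Transport of the Coulomb energy}

The second estimate below is a version of the commutator estimate of
\cite{LS18,Ser20}. With the splitting \eqref{eq:split} its proof is short.

\begin{lemma}\label{le:comm}
Let $\rho$ be $M$-admissible, and let $\mu$ consist of $N$ distinct points. If $b$ is a
bounded and $v$ a smooth vector field, both supported in $S_0$, then
\begin{gather}
\Big|\int b\cdot\nabla g*\sigma\Big|\lesssim\|b\|_\infty\int_S(1+|\bE|),\label{eq:lin}\\
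\Big|\iint_{x\ne y}\big(v(x)-v(y)\big)\cdot\nabla g(x-y)\dd\sigma\dd\sigma\Big|
\lesssim\|Dv\|_\infty\Big(\sum_{i\ne j}1_S(x_i)k(x_i-x_j)+\int_S(1+|\bE|^2)\Big).\notag
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:div}, $K\in L^1$ and \eqref{eq:count}. For the
second we write $\nabla g=\nabla k+\nabla\chi*\chi*g$. The contribution of $\nabla k$ is
bounded by means of $|x||\nabla k(x)|\lesssim k(x)+1_{B_1}(x)$ and \eqref{eq:count}.

The other contribution equals $-2\int\bE\cdot\chi*(v\sigma)$. The difference
$\chi*(v\sigma)-v\Div\bE$ is bounded by $C\|Dv\|_\infty n_\mu$ and vanishes at distance
greater than $1$ from $S_0$. So it is also controlled by \eqref{eq:count}. Finally, $\bE$
is a gradient, and hence
\[
\int v\cdot\bE\,\Div\bE=-\int Dv:\big(\bE\otimes\bE-\tfrac12|\bE|^2\,\mathrm{Id}\big).\qedhere
\]
\end{proof}

\subsection{Exponential moments along Euler--Poisson flows}

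Let $\phi:(-\infty,0]\times\T\to\R$ be smooth, and write $\phi_t=\phi(t,\cdot)$. We define
\begin{equation}\label{eq:fields}
v=\nabla\phi,\qquad w=\partial_t\phi+\tfrac12|v|^2,\qquad
\rho=\br-\Delta w,\qquad b=\rho v-\nabla\partial_tw .
\end{equation}
These functions satisfy
\begin{equation}\label{eq:EP}
\partial_t\rho+\Div(\rho v)=\Div b,\qquad\partial_tv+v\cdot\nabla v=\nabla g*\rho .
\end{equation}
For $b=0$ this is the pressureless Euler--Poisson system in imaginary time. Thus $b$
measures how far $\phi$ is from being a solution.

\begin{theorem}[Tilted ground states]\label{th:tilt}
Assume that $\phi_t$ and $\partial_t\phi_t$ tend to $0$ in $C^\infty(\T)$ as
$t\to-\infty$. Assume also that, for all $t\le0$, the field $v_t$ is supported in $S_0$,
the background $\rho_t$ is $M$-admissible, and
\[
\|Dv_t\|_\infty+\|D^2v_t\|_\infty\le\alpha e^{\omega t},\qquad
\|b_t\|_\infty\le\beta e^{\omega t},
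\]
where $\alpha\le M$. Then, for every ground state of $H$, the exponential moment
$Z=\EE\exp\big(2\int\phi_0\dd(\mu-\br)\big)$ under $\PP$ satisfies
\begin{equation}\label{eq:logZ}
\Big|\log Z-\int_{-\infty}^0\int_\T\big(\br|v|^2+|\nabla w|^2\big)\dd x\dd t\Big|
\lesssim(\alpha+\beta+\beta^2)|S| .
\end{equation}
Let $\dd\widetilde\PP=Z^{-1}\exp\big(2\int\phi_0\dd(\mu-\br)\big)\dd\PP$. For every
Lipschitz function $f$ whose gradient is supported in $S_0$ we have
\begin{equation}\label{eq:conc}
\widetilde\EE\Big|\int f\dd(\mu-\rho_0)\Big|\lesssim(1+\beta)\|\nabla f\|_\infty|S| .
\end{equation}
\end{theorem}

Estimate \eqref{eq:logZ} is two-sided, although $\Psi$ may change sign or be complex. No
spectral gap is assumed, and the ground state need not be unique.

\medskip\noindent\textit{Proof of Theorem \ref{th:tilt}:}

\step{Step 1. The parabolic equation:}
Put $\Phi_t=\sum_i\phi_t(x_i)$, $u_t=e^{\Phi_t}\Psi$ and $\psi_t=u_t/\|u_t\|$. We have
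\[
e^{\Phi_t}He^{-\Phi_t}=H+A_t-\frac12\sum_i|v_t(x_i)|^2,\qquad
A_t=\sum_i\Big(v_t(x_i)\cdot\nabla_i+\frac12\Div v_t(x_i)\Big).
\]
Hence $(\partial_t+A_t)u_t=-\big(H-e(\br)-\sum_iw_t(x_i)\big)u_t$. Since
$g*\rho_t=w_t-L^{-3}\int w_t$, this reads
\begin{equation}\label{eq:parab}
(\partial_t+A_t)u_t=-\big(H_{\rho_t}-e(\br)-c(t)\big)u_t,\qquad
c(t)=\br\int w_t+\frac12\int|\nabla w_t|^2 .
\end{equation}
The operator $A_t$ is antisymmetric. With $\mathcal R(t)=H_{\rho_t}[\psi_t]$ we get
\begin{equation}\label{eq:norm}
\frac{\mathrm d}{\mathrm dt}\Big(\log\|u_t\|^2-2\br\int\phi_t\Big)
=\int\big(\br|v_t|^2+|\nabla w_t|^2\big)-2\big(\mathcal R(t)-e(\br)\big).
\end{equation}

\step{Step 2. Lagrangian coordinates:}
Let $X_t$ be the flow of $v$ with $X_0=\mathrm{id}$. The operator
\[
(U_t\psi)(x_1,\dots,x_N)=\psi\big(X_t(x_1),\dots,X_t(x_N)\big)\prod_i\sqrt{\det DX_t(x_i)}
\]
is unitary, preserves the statistics, and satisfies $\partial_tU_t=U_tA_t$. Let
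$\mathfrak h_t$ be the quadratic form of $\widehat H_t=U_tH_{\rho_t}U_t^{-1}$. As a bounded
form on $H^1$, it is continuously differentiable in $t$.

We evaluate the derivative $\mathfrak h_t'$ at $U_t\psi$, for a normalized $\psi$. The
kinetic energy contributes
\[
-\operatorname{Re}\sum_i\int\Big(Dv_t(x_i)\nabla_i\psi\cdot\nabla_i\bar\psi
+\frac12\,\bar\psi\;\nabla\Div v_t(x_i)\cdot\nabla_i\psi\Big).
\]
If the particles move with $X_t$, then $\partial_t\sigma+\Div(v\sigma)=-\Div b$ by
\eqref{eq:EP}. The potential energy therefore contributes the expectation of
\[
\frac12\iint_{x\ne y}\big(v_t(x)-v_t(y)\big)\cdot\nabla g(x-y)\dd\sigma\dd\sigma
+\int b_t\cdot\nabla g*\sigma .
\]
Lemma \ref{le:comm}, \eqref{eq:count} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:hprime}
\big|\mathfrak h_t'[U_t\psi]\big|\lesssim e^{\omega t}
\Big(\alpha\,\cL_{\rho_t,S}[\psi]+\beta\sqrt{|S|\,\cL_{\rho_t,S}[\psi]}\Big).
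\end{equation}

\step{Step 3. The ground state energy:}
The number $e(\rho_t)$ is the minimum of $\mathfrak h_t$ on the unit sphere, so it is
locally Lipschitz in $t$. At a point of differentiability, its derivative is the value of
$\mathfrak h_t'$ at any minimizer. By Theorem \ref{th:local}, a ground state of
$H_{\rho_t}$ has local energy $O(|S|)$. Thus \eqref{eq:hprime} yields
\begin{equation}\label{eq:eprime}
\Big|\frac{\mathrm d}{\mathrm dt}e(\rho_t)\Big|\lesssim e^{\omega t}(\alpha+\beta)|S|
\qquad\text{for a.e. }t .
\end{equation}

\step{Step 4. Log-convexity:}
Since $\Psi\in H^2$, the curve $\hat u_t=U_tu_t$ is continuous in $H^2$ and continuously
differentiable in $H^1$. By \eqref{eq:parab} it solves
$\partial_t\hat u=-(\widehat H_t-e(\br)-c(t))\hat u$. Differentiating
$\mathcal R(t)=\mathfrak h_t[\hat u_t]/\|\hat u_t\|^2$ gives
\[
\mathcal R'(t)=\mathfrak h_t'[U_t\psi_t]-2\big\|(H_{\rho_t}-\mathcal R(t))\psi_t\big\|^2
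\le\mathfrak h_t'[U_t\psi_t].
\]
Let $\mathcal X(t)=\mathcal R(t)-e(\rho_t)+|S|$, so that $\mathcal X\ge|S|$. From
\eqref{eq:hprime}, \eqref{eq:eprime} and Theorem \ref{th:local} we obtain
\begin{equation}\label{eq:Gron}
\mathcal X'\le Ce^{\omega t}\big(\alpha\mathcal X+\beta\sqrt{|S|\mathcal X}\big).
\end{equation}
As $t\to-\infty$ with $N$ fixed, both $\mathcal R(t)$ and $e(\rho_t)$ tend to $e(\br)$, and
so $\mathcal X\to|S|$. Gronwall's lemma for $\sqrt{\mathcal X}$ gives
$\mathcal X\lesssim(1+\beta)^2|S|$. We insert this into \eqref{eq:Gron}, integrate, and
use \eqref{eq:eprime} once more. The result is
\[
|\mathcal R(t)-e(\br)|\lesssim e^{\omega t}(\alpha+\beta+\beta^2)|S| .
\]
Now \eqref{eq:logZ} follows by integrating \eqref{eq:norm}.

Finally, $\widetilde\PP$ is the law given by $|\psi_0|^2$, and
$\cL_{\rho_0,S}[\psi_0]\lesssim(1+\beta)^2|S|$ by Theorem \ref{th:local}. Since
$\int f\dd\sigma=\int\nabla f\cdot\nabla g*\sigma$, the bound \eqref{eq:conc} follows from
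\eqref{eq:lin}. \qed

\subsection{An example: smooth linear statistics}

The simplest choice of $\phi$ is a linear plasma oscillation in imaginary time. It
confirms the Bohm--Pines prediction on the level of moderate deviations.

\begin{corollary}\label{co:BP}
Let $0\ne f\in C_c^\infty(\R^3)$ be real, and put $X_R=\int f(x/R)\dd(\mu-\br)$. There are
$c,C>0$, depending on $f$ and $\br$, such that for $R\ge C$, $L\ge R^2$ and $|\tau|\le cR^2$,
\[
\Big|\log\EE e^{\tau X_R}-\frac\omega4\,\tau^2R\,\|\nabla f\|_2^2\Big|
\le C\Big(|\tau|R+\frac{|\tau|^3}R\Big).
\]
In particular, $\log\PP(X_R\ge s)=-(1+o(1))\,s^2/(\omega R\|\nabla f\|_2^2)$ if
$R\ll s\ll R^3$.
\end{corollary}

\begin{proof}
Take $\phi_t(x)=\frac\tau2e^{\omega t}f(x/R)$. Then $w=\omega\phi+\frac12|v|^2$ and
$b=-v\Delta w-\omega\nabla|v|^2$. We have $|\Delta w|\lesssim|\tau|/R^2$ and
$\|\nabla w\|_2^2\lesssim R^5\le L^3$, so $\rho_t$ is admissible for small $c$. Theorem
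\ref{th:tilt} applies with $|S|\lesssim R^3$, $\alpha\lesssim|\tau|/R^2$ and
$\beta\lesssim\tau^2/R^3$. The integral in \eqref{eq:logZ} equals
$\omega\|\nabla\phi_0\|_2^2+O(|\tau|^3/R)$, which proves the first claim. The second
follows from the G\"artner--Ellis theorem at speed $s^2/R$.
\end{proof}

\section{The charge in a domain as a layer problem}
\label{s:Layer}

The cheapest way to bring extra particles into a domain is to empty a layer outside the
boundary and to move its contents just across the boundary. For a deficit the two sides
are interchanged. The density in the layer changes by an amount of order one, so the
linear theory of Corollary \ref{co:BP} does not apply.

\begin{theorem}[Large charge fluctuations]\label{th:main}
Fix $\br>0$. The following statements hold as $R\to\infty$, uniformly over all $L\ge R^2$
with $\br L^3\in\mathbb N$ and all ground states of $H$.
\begin{enumerate}
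\item[(a)] Let $\Omega\subset\R^3$ be a bounded open set with $C^\infty$ boundary, and
assume $Q/R^2\to\infty$ and $Q/R^3\to0$. Then, for either sign,
\[
\log\PP\big(\pm\cQ(R\Omega)\ge Q\big)=-(1+o(1))\frac{Q^3}{3\br^{3/2}|\partial\Omega|^2R^4}.
\]
\item[(b)] With $I$ from \eqref{eq:I.rate} and fixed $y$ we have
\begin{align*}
R^{-5}\log\PP\big(\mu(B_R)\ge y^3\br|B_R|\big)&\to-\br^{3/2}I(y)&&\text{for }y>1,\\
R^{-5}\log\PP\big(\mu(B_R)\le y^3\br|B_R|\big)&\to-\br^{3/2}I(y)&&\text{for }0<y<1.
\end{align*}
\end{enumerate}
\end{theorem}

We make two comments before the proof. First, we compare with the classical plasma at
temperature $\omega/2$. Its predicted cost is $2/\omega$ times the least electrostatic
energy. A thin layer of width $h$ and area $A$ has energy $\br^2Ah^3/6$ and carries the
charge $Q=\br Ah$. This reproduces (a). In (b) the classical prediction tends to
$4\pi/45\approx0.279$ as $y\to0$ and grows like $y^6$ as $y\to\infty$. In contrast, we
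show in Appendix \ref{ss:values} that
\begin{equation}\label{eq:values}
I(0)=\frac{8\pi}5\Big(\frac3{35}-\frac8{315\sqrt3}\Big)\approx0.357,\qquad
\lim_{y\to\infty}\frac{I(y)}{y^5}=\frac{4\sqrt3\,\pi}5\log(2+\sqrt3).
\end{equation}
So the plasma analogy is exact for thin layers and fails for charges of volume order.

Second, letting $y\to0$ in (b) gives the hole estimate
\[
\limsup_{R\to\infty}R^{-5}\log\PP\big(\mu(B_R)=0\big)\le-\br^{3/2}I(0).
\]

\medskip\noindent\textit{Proof of Theorem \ref{th:main}:}

\step{Step 1. Layer coordinates:}
We treat all cases together. In (a) let $D=R\Omega$, $h=\pm Q/(\br|\partial D|)$ and
$\kappa=0$. In (b) let $D=B_R$, $\kappa=y-1$ and $h=\kappa R$. In both cases
$|h|\to\infty$. Let $d$ be the signed distance to $\partial D$, negative inside, and put
\[
\eta=d/h,\qquad m(s)=\int_0^s(1+\kappa s')^2\dd s',\qquad
\Sigma=|\partial D||h|,\qquad\Lambda=h^2\Sigma .
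\]
Up to a null set, $D_*=\{\eta<0\}$ is $D$ if $h>0$ and its complement if $h<0$. Since
$\cQ(\T)=0$, the event in the theorem is always
\[
\mathcal A=\big\{\mu(D_*)\ge\br|D_*|+\br\,\Sigma\,m(1)\big\}.
\]

Let $\eps>0$ be so small that $1+\kappa s>0$ on $\Xi=[-2\eps,1+2\eps]$, and set
$S_0=\{\eta\in\Xi\}$. Then $|S|\lesssim\Sigma$. On $S_0$ the function $d$ is smooth, with
$|D^2d|\lesssim R^{-1}$ and $|D^3d|\lesssim R^{-2}$. The image of Lebesgue measure on $S_0$
under $\eta$ has density $(1+o(1))\Sigma\,m'(\eta)$. Finally,
\[
\epsilon_R:=h\Delta d-m''(\eta)/m'(\eta)
\]
is $O(|h|/R)$ in case (a) and vanishes in case (b). So $\epsilon_R=o(1)$ on $S_0$.

\step{Step 2. The tilt:}
Let $\eta_0$ be a smooth increasing diffeomorphism of $\R$ that satisfies
$\eta_0(\xi)\le\xi$ and is the identity outside $\Xi$. From now on constants may depend on
$\eta_0$, $\eps$, $\kappa$ and $\Omega$. Let $V$, $P$ and $F$ be the velocity, density and
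acceleration from Proposition \ref{pr:layer}. We define
\[
\phi_t(x)=-h^2\int_{\eta(x)}^\infty V(t,s)\dd s .
\]
This function is smooth on $\T$, nonnegative, and nonincreasing in $\eta$. Using
$|\nabla d|=1$ and \eqref{eq:layerid}, the fields \eqref{eq:fields} on $S_0$ become
\[
v=hV\nabla d,\qquad\nabla w=hF\nabla d,\qquad\rho=P-\epsilon_RF,\qquad
b=-h\,\epsilon_RFV\,\nabla d .
\]
Outside $S_0$ we have $v=\nabla w=b=0$ and $\rho=\br$.

For large $R$, the density $\rho_t$ is bounded above and below. Moreover
$\|\rho_t\|_{-1}^2=\|\nabla w_t\|_2^2\lesssim\Lambda\lesssim R^5\le L^3$. Hence Theorem
\ref{th:tilt} applies with $M,\alpha=O(1)$ and $\beta=o(|h|)$. The error in
\eqref{eq:logZ} is $o(\Lambda)$.

\step{Step 3. The change of measure:}
From \eqref{eq:fields} and \eqref{eq:EP} we compute
\[
2\frac{\mathrm d}{\mathrm dt}\int\phi\,(\rho-\br)
=\int\big(2|\nabla w|^2+(\rho+\br)|v|^2-2v\cdot b\big).
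\]
We integrate in time and subtract \eqref{eq:logZ}. By Step 2 and \eqref{eq:action},
\[
2\int\phi_0(\rho_0-\br)-\log Z
=\int_{-\infty}^0\int\big(\rho|v|^2+|\nabla w|^2\big)+o(\Lambda)
=\Lambda\,\cJ(\eta_0)+o(\Lambda).
\]
Thus, with a deterministic error term,
\begin{equation}\label{eq:RN}
\log\frac{\mathrm d\widetilde\PP}{\mathrm d\PP}
=2\int\phi_0\dd(\mu-\rho_0)+\Lambda\,\cJ(\eta_0)+o(\Lambda).
\end{equation}
The definition of $P$ also shows that, for $\xi\in\Xi$,
\begin{equation}\label{eq:masslayer}
\int_{\{\eta<\eta_0(\xi)\}}\rho_0=\br|D_*|+\br\,\Sigma\,m(\xi)+o(\Sigma).
\end{equation}
Let $\cJ_*$ be the value of the last integral in \eqref{eq:action} for the map that sends
$[0,1]$ to $0$ and fixes all other points. By Appendix \ref{ss:values}, $\Lambda\cJ_*$ is
the cost asserted in the theorem.

\step{Step 4. The upper bound:}
Choose $\eta_0$ equal to the identity outside $[0,1]$. Then $\phi_0$ equals its maximum
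$\phi_{\max}=O(h^2)$ on $D_*$ and vanishes on $\{\eta\ge1\}$. By \eqref{eq:masslayer} with
$\xi=1$, on the event $\mathcal A$ we have
\[
\int\phi_0\dd(\mu-\rho_0)\ge\phi_{\max}\Big(\mu(D_*)-\int_{\{\eta<1\}}\rho_0\Big)\ge-o(\Lambda).
\]
Now \eqref{eq:RN} gives $\limsup\Lambda^{-1}\log\PP(\mathcal A)\le-\cJ(\eta_0)$. We can
choose a sequence of such maps with $\eta_0\to0$ pointwise on $(0,1)$. Then
$\cJ(\eta_0)\to\cJ_*$, which proves the upper bound.

\step{Step 5. The lower bound:}
Choose $\eta_0$ with $\eta_0(1+\eps)=-\eps$. Since $\eta_0\ge-2\eps$ on $\Xi$, we have
$\cJ(\eta_0)\le\cJ_*+C_0\eps$, where $C_0$ depends only on $\kappa$ and $\br$.

Let $f=\min\{1,(-\eta/\eps)_+\}$. Then $f\le1_{D_*}$ and $|\nabla f|\lesssim1/|h|$. By
\eqref{eq:masslayer},
\[
\int f\rho_0\ge\br|D_*|+\br\,\Sigma\,m(1+\eps)-o(\Sigma).
\]
Estimate \eqref{eq:conc} gives
\[
\widetilde\EE\Big|\int f\dd(\mu-\rho_0)\Big|=o(\Sigma),\qquad
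\widetilde\EE\Big|\int\phi_0\dd(\mu-\rho_0)\Big|=o(\Lambda).
\]
Recall that $m(1+\eps)>m(1)$. Hence, with $\widetilde\PP$-probability tending to one, the
event $\mathcal A$ occurs and $2\int\phi_0\dd(\mu-\rho_0)\le\eps\Lambda$. From \eqref{eq:RN}
we conclude
\[
\liminf\Lambda^{-1}\log\PP(\mathcal A)\ge-\cJ_*-(C_0+1)\eps .
\]
It remains to let $\eps\to0$. None of the error bounds depends on $L$ or on the choice of
$\Psi$. \qed

\appendix
\section{Evaluation of the layer action}
\label{s:App}

Here we solve \eqref{eq:EP} in planar and in radial symmetry. By Gauss's law the force on a
shell depends only on its position and on the mass it encloses. Each shell therefore moves
on its own.

\subsection{The layer flow}
\label{ss:flow}

Let $\kappa$, $m$, $\Xi$ and $\eta_0$ be as in Section \ref{s:Layer}. For $\xi\in\Xi$ and
$t\le0$ let $\eta(t,\xi)$ solve
\begin{equation}\label{eq:ODE}
\partial_t\eta=\omega(\eta-\xi)\,G(\eta,\xi),\qquad\eta(0,\xi)=\eta_0(\xi),\qquad
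G(\eta,\xi)=\sqrt{\frac{3+\kappa\eta+2\kappa\xi}{3+3\kappa\eta}} .
\end{equation}
For $\xi\notin\Xi$ we put $\eta(t,\xi)=\xi$.

\begin{proposition}\label{pr:layer}
Each map $\eta(t,\cdot)$ is an increasing diffeomorphism. Denote its inverse by
$\xi(t,\cdot)$, and regard
\[
V=\partial_t\eta,\qquad F=\partial_t^2\eta,\qquad
P=\br\,\frac{m'(\xi)\,\partial_\eta\xi}{m'(\eta)}
\]
as functions of $(t,\eta)$. Then $V\le0$. The functions $V$ and $F$ vanish outside $\Xi$
and are $O(e^{\omega t})$, together with all their derivatives. On $\Xi$ the function $P$
is bounded above and below by positive constants, and
\begin{equation}\label{eq:layerid}
F=\partial_tV+V\partial_\eta V,\qquad
P=\br-\frac{\partial_\eta(m'F)}{m'},\qquad\partial_tF=PV .
\end{equation}
Moreover,
\begin{equation}\label{eq:action}
\cJ(\eta_0):=\int_{-\infty}^0\int_\Xi(PV^2+F^2)\,m'\dd\eta\dd t
=2\br^{3/2}\int_\Xi m'(\xi)\int_{\eta_0(\xi)}^\xi(\xi-s)\,G(s,\xi)\dd s\dd\xi .
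\end{equation}
\end{proposition}

\begin{proof}
As $t$ decreases, $\eta(t,\xi)$ moves monotonically from $\eta_0(\xi)$ towards $\xi$. So it
stays in $\Xi$, and $V\le0$. Since $G(\xi,\xi)=1$, the function
\[
\Upsilon(\eta,\xi)=(\eta-\xi)\exp\int_\xi^\eta\Big(\frac1{G(s,\xi)}-1\Big)\frac{\mathrm ds}{s-\xi}
\]
is smooth on $\Xi^2$, and $\partial_\eta\Upsilon>0$. Along solutions of \eqref{eq:ODE} it
satisfies $\partial_t\Upsilon=\omega\Upsilon$. Hence $\eta$ is a smooth function of
$(e^{\omega t},\xi)\in[0,1]\times\Xi$, and it equals $\xi$ at $e^{\omega t}=0$.

Next we have
\[
\partial_\xi\big[(\eta-\xi)G\big]=-\frac{1+\kappa\xi}{(1+\kappa\eta)G}<0 .
\]
So $J=\partial_\xi\eta$ solves a linear equation $\partial_tJ=a_1J-a_2$ with $a_2>0$.
Since $J>0$ at $t=0$, it is positive for all $t<0$. It tends to $1$ as $t\to-\infty$, and
by compactness it is bounded below. This proves the assertions on regularity and the bounds.

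Differentiating \eqref{eq:ODE} gives
\[
F=\frac{\br}2\,\partial_\eta\big[(\eta-\xi)^2G^2\big]=\br\,\frac{m(\eta)-m(\xi)}{m'(\eta)},
\]
where the derivative is taken at fixed $\xi$. Together with
$\partial_t\xi=-V\partial_\eta\xi$, this yields \eqref{eq:layerid}.

The integrals $\int F^2m'\dd\eta$ and
$\int PV^2m'\dd\eta=\br\int(\partial_t\eta)^2m'(\xi)\dd\xi$ have the same time derivative,
namely $2\int PVFm'\dd\eta$. Both vanish as $t\to-\infty$, so they are equal. Thus
$\cJ(\eta_0)=2\br\iint(\partial_t\eta)^2\dd t\;m'(\xi)\dd\xi$. The substitution
$s=\eta(t,\xi)$ gives \eqref{eq:action}.
\end{proof}

\subsection{Values of the rate}
\label{ss:values}

By definition,
\[
\cJ_*=2\br^{3/2}\int_0^1m'(\xi)\int_0^\xi(\xi-s)\,G(s,\xi)\dd s\dd\xi .
\]
For $\kappa=0$ this equals $\br^{3/2}/3$, and therefore
$\Lambda\cJ_*=Q^3/(3\br^{3/2}|\partial D|^2)$. For $\kappa=y-1$ we have
$\Lambda=4\pi|\kappa|^3R^5$. The substitutions $a=1+\kappa\xi$ and $r=1+\kappa s$ then give
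$\Lambda\cJ_*=\br^{3/2}R^5I(y)$.

To obtain \eqref{eq:values}, we substitute $a=rs$ in \eqref{eq:I.rate} for $y=0$, and
$r=as$ for $y\to\infty$. This gives
\[
I(0)=\frac{8\pi}5\int_0^1s^2(1-s)\sqrt{\frac{1+2s}3}\dd s,\qquad
\lim_{y\to\infty}\frac{I(y)}{y^5}=\frac{8\pi}5\int_0^1(1-s)\sqrt{\frac{s+2}{3s}}\dd s .
\]
The two integrals equal $\frac3{35}-\frac8{315\sqrt3}$ and
$\frac{\sqrt3}2\log(2+\sqrt3)$, respectively.

\end{document}
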